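# Every sufficiently large integer is the number of groups of some order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\operatorname{gnu}(n)$ be the number of isomorphism classes of groups of order $n$. The gnu-hunting conjecture asserts that every positive integer is a value of this function. We prove it for all integers above an effectively computable bound. Orders of the single shape $7abc\,q^2r^3$ suffice. We also show that, for large $N$, the least $n$ with $\operatorname{gnu}(n)=N$ is at most a fixed power of $N$.

## 1. Introduction

### The problem and earlier results

Call $N$ a *group number* if $N=\operatorname{gnu}(n)$ for some $n$. R. K. Dennis conjectured that every positive integer is a group number (see [OEIS]). The problem is discussed by Blackburn, Neumann and Venkataraman [BNV, Ch. 21], and Conway, Dietrich and O'Brien [CDO] call it the *gnu-hunting conjecture*. It is still listed as open in the 2026 account [K].

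The best previous results I know of are the following.

* Dennis verified by computation that every $N<10^7$ is a group number (see [BNV], [CDO], [K]).
* The equation $\operatorname{gnu}(n)=N$ has been solved completely for $N\le 7$; see Mahmoud [M] and the work of Miller cited there.
* Exact formulas for $\operatorname{gnu}(n)$ are known for squarefree $n$ (Hölder; see [BNV, Prop. 21.5]), for $n$ with at most four prime factors [E], and for cubefree $n$ (Dietrich and Jefferies [DJ]). They give infinite families of group numbers. For instance, $p+2$ is a group number for every prime $p$, so there are $\gg Y/\log Y$ group numbers up to $Y$.

I know of no earlier proof that the group numbers even have positive density.

### New results

**Theorem 1.** *There are effectively computable constants $N_0$ and $C$ with the following property. For every integer $N\ge N_0$ there are infinitely many $n=7abc\,q^2r^3$, with $7,a,b,c,q,r$ distinct odd primes, such that $\operatorname{gnu}(n)=N$. One of them satisfies $n\le CN^{303}$.*

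Thus the conjecture has at most finitely many exceptions. I do not prove that it has none: I have not computed $N_0$, and the range $10^7\le N<N_0$ is not treated here.

Theorem 1 also bounds $\operatorname{moa}(N)$, the least $n$ with $\operatorname{gnu}(n)=N$, which was studied in [CDO]. Since moa is injective, at most $\sqrt Y$ integers $N\le Y$ have $\operatorname{moa}(N)\le\sqrt N$. Hence $\log\operatorname{moa}(N)\asymp\log N$ for almost all $N$. The exponent $303$ has not been optimised.

The main step is to find orders at which gnu is a *linear* function of three independently varying primes. Let $n=7abc\,q^2r^3$ be as in Theorem 1, and write $\operatorname{ord}_u(v)$ for the multiplicative order of $v$ modulo $u$. For distinct primes $u,v\mid n$, write $u\to v$ if $\operatorname{ord}_u(v)$ is at most the exponent of $v$ in $n$. Call $n$ **admissible** if its arrows are exactly the following six, with the stated orders.

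| $u\to v$ | $7\to c$ | $a\to q$ | $b\to q$ | $c\to q$ | $b\to r$ | $c\to r$ |
|---|---|---|---|---|---|---|
| $\operatorname{ord}_u(v)$ | 1 | 1 | 2 | 2 | 2 | 3 |

**Theorem 2.** *If $n=7abc\,q^2r^3$ is admissible, then*
$$\operatorname{gnu}(n)=\frac{45a+36b+4c+641}{6}.$$

### The method

Our count resembles the way Martin and Troupe [MT, §2] count subgroups of $(\mathbb Z/k\mathbb Z)^\times$. They read off its Sylow subgroups from additive functions such as
$$\omega_p(k)=\#\{\text{primes }\ell\mid k:\ \ell\equiv1 \bmod p\}.$$
Gaussian binomial coefficients then express the number of $p$-subgroups as a polynomial in $p$, whose degree is governed by these functions. In [MT, §8] they produce extreme values by choosing the prime factors of $k$ in arithmetic progressions. We also choose primes in progressions, but to produce exact values.

Let $T$ be a product of multiplicative groups of finite fields. Let $\omega_p$ be the number of these fields whose size is $1\bmod p$. Then $T$ has $(p^{\omega_p}-1)/(p-1)$ subgroups of order $p$. This number does not depend on $p$ when $\omega_p\le1$, and it equals $p+1$ when $\omega_p=2$. Within a single $T$, the contributions of different primes multiply.

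The new point is that they can be made to add. We reduce Theorem 2 to counting classes of cyclic subgroups in groups such as $\mathrm{GL}_2(q)\times \mathrm{GL}_3(r)$. This group has six classes of maximal tori $T$. For admissible $n$, the vectors $(\omega_a,\omega_b,\omega_c)$ are as follows.

| | $(\mathbb F_r^\times)^3$ | $\mathbb F_{r^2}^\times\times\mathbb F_r^\times$ | $\mathbb F_{r^3}^\times$ |
|---|---|---|---|
| $(\mathbb F_q^\times)^2$ | $(2,0,0)$ | $(2,1,0)$ | $(2,0,1)$ |
| $\mathbb F_{q^2}^\times$ | $(1,1,1)$ | $(1,2,1)$ | $(1,1,2)$ |

Each coordinate equals $2$ somewhere, but no two do so at once. This is why the count is linear in $a,b,c$, with no cross terms. The prime $7$ removes a congruence obstruction: without it the count is always divisible by $4$. A routine variant of Vinogradov's three primes theorem then gives Theorem 1.

## 2. Proof of Theorem 2

Throughout this section $n$ is admissible. We use the Schur–Zassenhaus theorem and two other standard facts [H, I.18, III.3, IV.2].

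**(G1)** If a prime $p$ divides $|G|$ exactly once and $\gcd(p-1,|G|)=1$, then $G$ has a characteristic subgroup of index $p$. This is a case of Burnside's normal complement theorem.

**(G2)** If $P$ is a $p$-group with Frattini subgroup $\Phi(P)$, then the kernel of $\operatorname{Aut}(P)\to\operatorname{Aut}(P/\Phi(P))$ is a $p$-group.

We write $\Gamma(P)$ for the image of the map in (G2). It is a subgroup of $\mathrm{GL}_d(p)$, where $p^d=|P/\Phi(P)|$.

**Lemma 3.** *Let $k\mid 7abc$. Every group $G$ of order $kq^2r^3$ has the form $(Q\times R)\rtimes H$, with $|Q|=q^2$, $|R|=r^3$ and $|H|=k$. If $k\mid abc$, then every group of order $k$ is cyclic.*

*Proof.* No arrow enters $7$, $a$ or $b$, and the only arrow entering $c$ comes from $7$. So we may apply (G1) successively to those of $7,a,b,c$ that divide $k$, in this order. This gives a characteristic subgroup $K$ of order $q^2r^3$.

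There is no arrow between $q$ and $r$, so Sylow's theorem shows that both Sylow subgroups of $K$ are normal. Thus $K=Q\times R$, and Schur–Zassenhaus supplies $H$.

If $k\mid abc$, then by (G1) a group of order $k$ has a normal $p$-complement for every $p\mid k$. It is therefore nilpotent of squarefree order, hence cyclic. ∎

**Lemma 4.** $\operatorname{gnu}(n)=\operatorname{gnu}(abc\,q^2r^3)+\operatorname{gnu}(ab\,q^2r^3)$.

*Proof.* Let $G=(Q\times R)\rtimes H$ have order $n$. There is no arrow from $7$ to $q$ or $r$, so $7\nmid|\operatorname{Aut}(Q\times R)|$ by (G2). Hence every element of order $7$ in $H$ centralises $Q\times R$.

By (G1) and Lemma 3, $H=C_{abc}\rtimes C_7$, and $C_7$ acts trivially on $C_{ab}$. There are two cases.

* If $C_7$ also acts trivially on $C_c$, then $G\cong C_7\times G_1$ with $|G_1|=abc\,q^2r^3$.
* Otherwise $H=F\times C_{ab}$, where $F$ is the unique nonabelian group of order $7c$. Since $F$ is generated by its elements of order $7$, it centralises $Q\times R$. So $G\cong F\times G_2$ with $|G_2|=ab\,q^2r^3$.

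The cases are disjoint, since only in the first is a Sylow $7$-subgroup central. In each case $G_i$ is a normal Hall subgroup, so it is determined by $G$, and it can be any group of its order. ∎

The next reduction is standard in group enumeration; compare [DJ, §2].

**Lemma 5.** *Fix $Q$, $R$ and $m\mid abc$. The isomorphism classes of groups $(Q\times R)\rtimes C_m$ correspond bijectively to the conjugacy classes of cyclic subgroups of order dividing $m$ in $\Gamma(Q)\times\Gamma(R)$.*

*Proof.* Put $K=Q\times R$, and let $\rho,\rho':C_m\to\operatorname{Aut}(K)$ be homomorphisms. An isomorphism $K\rtimes_\rho C_m\to K\rtimes_{\rho'}C_m$ maps $K$ to $K$. By Schur–Zassenhaus we may compose it with an inner automorphism so that it also maps $C_m$ to $C_m$. Its restriction to $K$ then conjugates $\rho(C_m)$ to $\rho'(C_m)$.

Conversely, conjugate images give isomorphic groups, because two surjections from $C_m$ onto the same group differ by an automorphism of $C_m$. So we are counting conjugacy classes of cyclic subgroups of order dividing $m$ in $\operatorname{Aut}(K)$.

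By (G2), the kernel of the surjection $\operatorname{Aut}(K)\to\Gamma(Q)\times\Gamma(R)$ has order prime to $m$. By Schur–Zassenhaus, every cyclic subgroup of order dividing $m$ in the quotient lifts isomorphically, and the lift is unique up to conjugacy. ∎

We now list the groups $\Gamma$. For $Q=C_{q^2}$ and $Q=C_q^2$, we have $\Gamma(Q)=\mathrm{GL}_1(q)$ and $\mathrm{GL}_2(q)$ respectively. There are five groups $R$.

* For $R=C_r^3$, we have $\Gamma(R)=\mathrm{GL}_3(r)$.
* For the Heisenberg group, $\Gamma(R)=\mathrm{GL}_2(r)$, because this group is free on two generators among groups of exponent $r$ and class at most $2$.
* For $R=C_{r^3}$, we have $\Gamma(R)=\mathrm{GL}_1(r)$.
* In each of the two groups of exponent $r^2$, the elements of order dividing $r$ form a characteristic subgroup of index $r$. So $\Gamma(R)$ is triangular, of order dividing $r(r-1)^2$.

For the last three of these five groups, $|\Gamma(R)|$ is prime to $abc$.

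**Lemma 6.** *Put $x=(a-1)/2$, $y=(b-1)/2$ and $z=(c-1)/6$. Then*
$$\operatorname{gnu}(abc\,q^2r^3)=8x+8y+4z+76,\qquad \operatorname{gnu}(ab\,q^2r^3)=7x+4y+45.$$

*Proof.* Let $m\in\{ab,abc\}$. By Lemmas 3 and 5, we must count conjugacy classes of subgroups $\langle(g_1,g_2)\rangle$ of $\Gamma(Q)\times\Gamma(R)$ with $g_1^m=g_2^m=1$, and then sum over $Q$ and $R$.

Identify the $m$-th roots of unity in each of $\overline{\mathbb F}_q$ and $\overline{\mathbb F}_r$ with the additive group $\mathbb Z/m$. A matrix $g_1\in\mathrm{GL}_i(q)$ with $g_1^m=1$ is semisimple, so its conjugacy class is determined by its multiset $E_1$ of eigenvalues. This can be any multiset of size $i$ in $\mathbb Z/m$ that is stable under multiplication by $q$. In the same way $g_2$ is described by an $r$-stable multiset $E_2$, except that $g_2=1$ is forced for the last three groups $R$.

The classes of cyclic subgroups therefore correspond to the orbits of $(\mathbb Z/m)^\times$ on the pairs $(E_1,E_2)$.

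*The possibilities for $E_2$.* An element of order $d$ in $\mathbb Z/m$ has an orbit of size $\operatorname{ord}_d(r)$ under multiplication by $r$. This size is at most $3$ only for $d=1,b,c$. So $E_2$ has one of three types.

* Type $0$: all entries are zero. This occurs for all five groups $R$.
* Type $b$: $\{w,rw\}$ or $\{w,rw,0\}$, with $w$ of order $b$. This occurs for two groups $R$.
* Type $c$: $\{w,rw,r^2w\}$, with $w$ of order $c$. This occurs for one group $R$, and only if $c\mid m$.

For a fixed $R$ admitting type $p\in\{b,c\}$, the multisets of that type form a copy of $\mathbb F_p^\times/\langle r\rangle$. The group $(\mathbb Z/m)^\times$ acts on it transitively, through its factor $\mathbb F_p^\times$.

*Split $E_1$.* Suppose that every entry of $E_1$ is fixed by $q$, that is, has order dividing $a$. If $Q$ is cyclic, there are two orbits of such multisets.

If $Q=C_q^2$, there is the zero multiset, and the other orbits correspond to the $a+1$ lines in $\mathbb F_a^2$, taken up to interchanging the coordinates. The interchange fixes exactly two lines. Summing over both groups $Q$, the number of orbits is
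$$2+1+\frac{a+3}{2}=x+5.$$
The action on $E_1$ is through $\mathbb F_a^\times$, and the action on $E_2$ is through the other factors of $(\mathbb Z/m)^\times$. So each $R$ and each available type of $E_2$ contribute $x+5$ orbits of pairs.

*Nonsplit $E_1$.* Otherwise $Q=C_q^2$ and $E_1=\{v,qv\}$, where the order $d$ of $v$ divides $m$ but not $a$. Every such $d$ occurs, since $q^2\equiv1 \pmod m$. For each $d$ these multisets form one orbit, with stabiliser
$$\{t\in(\mathbb Z/m)^\times:\ t\equiv1\text{ or }q \pmod d\}.$$
For $p\in\{b,c\}$ dividing $m$, the image of this stabiliser in $\mathbb F_p^\times$ is the whole group if $p\nmid d$, and is $\{\pm1\}$ if $p\mid d$. So the number of its orbits on multisets of type $p$ is $1$ if $p\nmid d$, and is $|\mathbb F_p^\times/\langle-1,r\rangle|$ if $p\mid d$. This index equals $y$ for $p=b$ and $z$ for $p=c$.

The numbers of orbits of pairs are therefore as follows.

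| $E_1$ | type $0$ (five $R$) | type $b$ (two $R$) | type $c$ (one $R$) |
|---|---|---|---|
| split | $x+5$ | $x+5$ | $x+5$ |
| each of $d=b,\ ab$ | $1$ | $y$ | $1$ |
| each of $d=c,\ ac$ | $1$ | $1$ | $z$ |
| each of $d=bc,\ abc$ | $1$ | $y$ | $z$ |

For $m=abc$ the total is
$$8(x+5)+2\big[(6+2y)+(7+z)+(5+2y+z)\big]=8x+8y+4z+76.$$
For $m=ab$ only the first two rows and the types $0$ and $b$ occur. The total is
$$7(x+5)+2(5+2y)=7x+4y+45.\qquad∎$$

Lemmas 4 and 6 give
$$\operatorname{gnu}(n)=15x+12y+4z+121=\frac{45a+36b+4c+641}{6},$$
which proves Theorem 2. ∎

As a check, the same count with $R$ or $Q$ omitted gives $\operatorname{gnu}(aq^2)=x+5$, $\operatorname{gnu}(abq^2)=x+7$, $\operatorname{gnu}(br^3)=7$ and $\operatorname{gnu}(cr^3)=6$. These agree with the known formulas for orders with at most four prime factors [E], [M].

## 3. A linear equation in three primes

**Proposition 7.** *There is an effectively computable $M_0$ with the following property. If $M\ge M_0$, $\gcd(M,6)=1$ and $X=M/128$, then*
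$$M=45a+36b+4c$$
*for some distinct primes $a,b,c\in(X,2X]$ with $c\equiv1$ and $a,b\not\equiv1\pmod 7$.*

This is a standard application of Vinogradov's method. We give the proof so that the local conditions and the effectivity can be checked.

All implied constants in this section, and the positive constants $\kappa_i$, are absolute and effective. Put $L=\log X$, $P=L^{12}$ and $e(t)=e^{2\pi it}$. We use three classical results.

**(A1)** (Vinogradov; [D, Ch. 25].) If $\gcd(v,w)=1$ and $|\gamma-v/w|\le w^{-2}$, then
$$\sum_{X<p\le2X}(\log p)\,e(p\gamma)\ll\big(Xw^{-1/2}+X^{4/5}+X^{1/2}w^{1/2}\big)L^4.$$

**(A2)** (Page; [D, Chs. 14 and 20].) Uniformly for $k\le7P$, $\gcd(v,k)=1$ and $X\le t\le2X$,
$$\sum_{\substack{p\le t\\ p\equiv v\ (k)}}\log p=\frac{t}{\varphi(k)}-\mathbf 1_{f\mid k}\,\frac{\chi(v)\,t^\beta}{\beta\,\varphi(k)}+O\big(Xe^{-\kappa_1\sqrt L}\big).$$
The second term may be absent. If it is present, $\chi$ is a single primitive real character depending only on $X$, $f$ is its conductor, and $\beta\in(\frac12,1)$ satisfies $1-\beta\gg1/f$.

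**(A3)** (Gauss sums; [MV, Theorem 9.12].) If $\psi$ is a character modulo $k$ with conductor $f^*$, then for every integer $s$,
$$\Big|\sum_{v \bmod k}\psi(v)e(sv/k)\Big|\le\frac{\sqrt{f^*}\,\varphi(k)}{\varphi(k/\gcd(k,s))}.$$

*Proof of Proposition 7.* Put $(k_1,k_2,k_3)=(45,36,4)$ and $\rho_3=1$. Any two five-element subsets of $\mathbb Z/7$ meet, so there are $\rho_1,\rho_2\in\{2,\dots,6\}$ with $\sum k_i\rho_i\equiv M\pmod7$. Define
$$S_i(\alpha)=\sum_{\substack{X<p\le2X\\p\equiv\rho_i\ (7)}}(\log p)\,e(k_ip\alpha),\qquad W=\int_{\mathbb R/\mathbb Z}S_1(\alpha)S_2(\alpha)S_3(\alpha)\,e(-M\alpha)\,d\alpha.$$
Then $W$ counts prime solutions in the chosen residue classes, each with weight $O(L^3)$. Only $O(X)$ solutions have two equal primes. So it suffices to prove $W\gg X^2$.

The major arcs are the intervals $|\alpha-u/h|\le P/X$ with $h\le P$ and $\gcd(u,h)=1$. They are disjoint for large $X$. Their complement is the set of minor arcs.

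*Minor arcs.* The sum $S_3(\alpha)$ is a linear combination, with bounded coefficients, of the sums in (A1) at $\gamma=4\alpha+j/7$, for $0\le j\le6$. For each such $\gamma$, Dirichlet's approximation theorem gives a reduced fraction $v/w$ with $w\le X/P$ and $|\gamma-v/w|\le P/(wX)$.

If $w\le P/28$, then $\alpha$ lies within $P/X$ of $(7v-jw)/(28w)$, and so lies on a major arc. On the minor arcs we therefore have $w>P/28$, and (A1) gives $S_3(\alpha)\ll XL^{-2}$. Parseval's identity gives $\int|S_i|^2\ll XL$. By Cauchy–Schwarz, the minor arcs contribute $O(X^2/L)$ to $W$.

*Major arcs.* Let $h'=\operatorname{lcm}(h,7)$. Write $\mathbb E_i$ for the average over the $\varphi(h')/6$ reduced classes $v\bmod h'$ with $v\equiv\rho_i \pmod 7$. Put
$$A_i(u/h)=\mathbb E_i\,e(k_iuv/h),\qquad B_i(u/h)=\mathbb E_i\,\chi(v)e(k_iuv/h),$$
where $B_i$ is taken to be $0$ unless $\chi$ exists and $f\mid h'$. Detecting the congruence modulo $7$ by characters and applying (A3), we get
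$$A_i(u/h)\ll\frac1{\varphi(h)},\qquad B_i(u/h)\ll\frac{\sqrt f}{\varphi(h)}.\tag{1}$$
For $s\in\{1,\beta\}$, put
$$I_s(\eta)=\int_X^{2X}t^{s-1}e(t\eta)\,dt\ll X^{s-1}\min(X,|\eta|^{-1}).\tag{2}$$
By (A2) and partial summation, for $h\le P$ and $|\eta|\le P/X$,
$$6S_i(u/h+\eta)=A_i(u/h)I_1(k_i\eta)-B_i(u/h)I_\beta(k_i\eta)+O\big(Xe^{-\kappa_2\sqrt L}\big).$$
Multiply these three expressions and integrate. The major arcs have total measure $O(P^3/X)$, so the error terms contribute $O(X^2/L)$.

A term containing some $B_i$ vanishes unless $f_0=f/\gcd(f,7)$ divides $h$. By (1) and (2), all such terms together contribute
$$\ll X^{1+\beta}f^{3/2}\sum_{f_0\mid h}\frac1{\varphi(h)^2}\ll\frac{X^{1+\beta}f^{3/2}}{\varphi(f_0)^2}\ll X^{1+\beta}f^{-1/3}.$$
If $f>L^{1/2}$, this is $O(X^2L^{-1/6})$. If $f\le L^{1/2}$, then $1-\beta\gg L^{-1/2}$, so $X^{\beta-1}\le e^{-\kappa_3\sqrt L}$ and the same bound holds.

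For the remaining term, put
$$T(h)=\sum_{\substack{u\bmod h\\\gcd(u,h)=1}}A_1(u/h)A_2(u/h)A_3(u/h)\,e(-Mu/h).$$
By (1), which holds for all $h$, we have $T(h)\ll\varphi(h)^{-2}$. By this and (2), we may extend the sum to all $h\ge1$ and the integral to all $\eta\in\mathbb R$, at a cost of $O(X^2/L)$. Fourier inversion gives
$$216\,W=\mathfrak S\,J\,X^2+O(X^2L^{-1/6}),\qquad \mathfrak S=\sum_{h\ge1}T(h).\tag{3}$$
Here $J$ is the probability density at $128$ of $45t_1+36t_2+4t_3$, where the $t_i$ are independent and uniform on $[1,2]$. It is a positive absolute constant, because $85<128<170$.

*The singular series.* Let $U_1,U_2,U_3$ be independent, with $U_i$ uniform on the units of $\widehat{\mathbb Z}=\prod_\ell\mathbb Z_\ell$ that are congruent to $\rho_i$ modulo $7$. Put $Z=\sum k_iU_i$. Then $T(h)$ is the expectation of Ramanujan's sum modulo $h$ at $Z-M$. The components of $Z$ at different primes are independent, so $T$ is multiplicative.

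For each prime $\ell$ and each $s\ge1$,
$$\sum_{j=0}^sT(\ell^j)=\ell^s\Pr(Z\equiv M\bmod\ell^s)=\ell\Pr(Z\equiv M\bmod\ell)=:\sigma_\ell.$$
The second equality holds because some $k_i$ is prime to $\ell$, and $U_i$ is uniform among the lifts of its class modulo $\ell$. Thus $\mathfrak S=\prod_\ell\sigma_\ell$.

Since $\gcd(M,6)=1$, we have $\sigma_2=2$ and $\sigma_3=3/2$. The choice of the $\rho_i$ gives $\sigma_7=7$. For every other prime $\ell$, each residue class equals $36v_2+4v_3$ for at least $\ell-2$ pairs of units $v_2,v_3$ modulo $\ell$. Hence
$$\sigma_\ell\ge\frac{\ell(\ell-2)}{(\ell-1)^2}=1-\frac1{(\ell-1)^2}.$$
It follows that $\mathfrak S\ge21\prod_{j\ge4}(1-j^{-2})>1$. Now (3) gives $W\gg X^2$ once $M$ exceeds an effectively computable bound. ∎

## 4. Proof of Theorem 1

Let $N$ be large, and put $M=6N-641$, so that $M\equiv1\pmod6$. Take $a,b,c\in(X,2X]$ from Proposition 7. We may assume $X>7$. Reducing $M=45a+36b+4c$ modulo $3$ gives $c\equiv1\pmod3$. So there is a residue $\zeta$ of order $3$ modulo $c$.

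By the Chinese remainder theorem and Dirichlet's theorem, we can choose a prime $q$ with
$$q\equiv3\pmod7,\qquad q\equiv1\pmod a,\qquad q\equiv-1\pmod{bc}.$$
Then $q\ge bc-1>2X$. Next choose a prime $r$ with
$$r\equiv3\pmod7,\qquad r\equiv2\pmod{aq},\qquad r\equiv-1\pmod b,\qquad r\equiv\zeta\pmod c.$$
Since $r\neq2$, we have $r>aq$.

We check that $n=7abc\,q^2r^3$ is admissible. The six required arrows are present, with the required orders. There are no others, for the following reasons.

* No arrow enters $7$, since the other five primes exceed $7$.
* The only arrow leaving $7$ goes to $c$. Indeed $a,b\not\equiv1\pmod7$, while $q$ and $r$ have order $6$ modulo $7$.
* There are no arrows among $a,b,c$. If $u,v$ are odd primes with $u\mid v-1$, then $v>2u$, which is impossible within $(X,2X]$.
* There is no arrow from $q$ or $r$ to any of $a,b,c$, since $q,r>2X$.
* There is no arrow $r\to q$, since the prime $r>q+1$ does not divide $(q-1)(q+1)$.
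* There is no arrow $a\to r$ or $q\to r$, since $2$ has order greater than $3$ modulo every prime exceeding $7$.

Theorem 2 now gives
$$\operatorname{gnu}(n)=\frac{M+641}{6}=N.$$
There are infinitely many choices of $r$, and hence of $n$.

Finally, Linnik's theorem, with the exponent of Xylouris [X], says that the least prime in a reduced class modulo $k$ is $O(k^5)$, with an effective constant. So we may take $q\ll(7abc)^5\ll N^{15}$ and $r\ll(7abcq)^5\ll N^{90}$. Then $n\ll N^{3+30+270}=N^{303}$. ∎
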